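\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{outline}[theorem]{Outline}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\kk}{\mathbf k}
\newcommand{\ii}{\mathrm i}
\newcommand{\B}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\vecd}{\overrightarrow{d}}
\newcommand{\vecl}{\overrightarrow{\ell}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
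\DeclareMathOperator{\hol}{hol}

\begin{document}

\title{BPS States and the Isometry Property\\ of Harmonic Maps to Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Katzarkov, Noll, Pandit and Simpson proved that all harmonic maps to buildings with the spectral curve of Berk--Nevins--Roberts induce the same distances. They conjectured the same for every $\SL_3$ spectral curve without BPS states. This paper treats the question for compact Riemann surfaces and Bruhat--Tits buildings of $\SL_r$, in every rank.

The main theorem states that a simply branched spectral curve without BPS states determines all translation vectors exactly, and all distances up to a bounded error, over arbitrary valued fields. Consequently the growth exponents of the monodromy eigenvalues in the Riemann--Hilbert and Hitchin WKB problems exist as limits, agree with each other, and are rational multiples of real periods.

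It is also shown that the bounded error cannot be removed when $r\geq 3$. Exact equality of distances fails on an open subset of a Hitchin base. Thus the conjecture is false, and no genericity hypothesis on the spectral curve repairs it.
\end{abstract}

\tableofcontents

\section{Introduction}

A family of flat connections going to infinity leaves behind two objects: a spectral curve, and an action of the fundamental group on a building. Katzarkov, Noll, Pandit and Simpson \cite{KNPS} linked the two by a harmonic map, and asked how much of the second is determined by the first.

Let $X$ be a compact Riemann surface of genus at least two. A point $\phi$ of the $\SL_r$ Hitchin base is a spectral curve $\Sigma\subset T^*X$, with tautological form $\lambda$ and local sheets $\phi_1,\dots,\phi_r$. We call it \emph{simply branched} if its discriminant has simple zeros. This is an open dense condition, and it makes $\Sigma$ smooth and connected. Let $X^*$ be the complement of the branch points.

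Let $K$ be a field with a non-archimedean absolute value. The building $\B(K)$ of $\SL_r(K)$ is the set of norms of determinant one on $K^r$ that admit an orthogonal basis \cite{Par00}. Any two such norms have a common orthogonal basis. Their \emph{vector distance} $\vecd=(d_1\geq\dots\geq d_r)$ lists the logarithms of the ratios of their values on that basis. A \emph{harmonic $\phi$-map} is a continuous map
$$h:\widetilde X\to\B(K),$$
equivariant for some $\rho:\pi_1(X)\to\SL_r(K)$, which away from the branch points lands locally in an apartment and has differential $(\re\phi_1,\dots,\re\phi_r)$; see \cite[\S\S3.1--3.2]{KNPS}. The \emph{translation vector} $\vecl_\rho(\gamma)=(\ell_1\geq\dots\geq\ell_r)$ lists the logarithms of the absolute values of the eigenvalues of $\rho(\gamma)$.

\subsection{The isometry property}

The main theorem of \cite{KNPS} concerns the curve $p^3-3p+x=0$ over $\cc$ \cite{BNR}. It factors every harmonic $\phi$-map through a universal one, isometrically on the image of the surface. In particular:
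\begin{quote}
\emph{the function $\vecd(h(P),h(Q))$ is the same for all harmonic $\phi$-maps $h$.}
\end{quote}
We call this the \emph{isometry property}. It is the part of the theorem that computes WKB exponents. For general $\phi$, the expected obstruction is given by the finite webs of Gaiotto, Moore and Neitzke \cite{GMN}.

\begin{definition}\label{bps}
A \emph{leaf segment} is an arc $c$ in $X$, with interior in $X^*$, together with two lifts $c_i,c_j$ to $\Sigma$ such that $(\phi_i-\phi_j)(c')\in\ii\rr_{>0}$. A \emph{BPS state} is a non-empty finite collection of leaf segments for which $\sum(c_i-c_j)$ is a cycle on $\Sigma$.
\end{definition}

The period of a BPS state lies in $\ii\rr_{>0}$. So for any simply branched $\phi$, the curve $e^{\ii\theta}\phi$ has no BPS states for all but countably many $\theta$.

For $\SL_2$, the absence of BPS states implies the isometry property \cite[\S2]{KNPS2}. The same implication was conjectured for $\SL_3$ in \cite{KNPS2} and \cite[\S1]{KPS}. In the formulation of \cite{KPS}, if there are no BPS states then there should be a pre-building through which every harmonic $\phi$-map factors, isometrically for the vector distance.

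\subsection{The results}

The main theorem shows that the absence of BPS states gives the isometry property in the large, in every rank.

\begin{theorem}\label{main}
Let $\phi$ be simply branched and without BPS states. Let $h$ and $h'$ be harmonic $\phi$-maps to $\B(K)$ and $\B(K')$, equivariant for $\rho$ and $\rho'$, where $K$ and $K'$ are arbitrary valued fields.
\begin{enumerate}
\item For every $\gamma\in\pi_1(X)$ we have $\vecl_\rho(\gamma)=\vecl_{\rho'}(\gamma)$. Denote this vector by $\vecl^{\,\phi}(\gamma)$.
\item If its entries satisfy $\ell_k>\ell_{k+1}$, then $\ell_1+\dots+\ell_k=\re\int_z\lambda$ for some $z\in H_1(\Sigma,\zz)$.
\item The difference $\vecd(h(P),h(Q))-\vecd(h'(P),h'(Q))$ is bounded on $\widetilde X\times\widetilde X$.
\end{enumerate}
\end{theorem}

No independence of periods is assumed. The curve may have many vanishing or purely imaginary periods, as long as none is carried by a web.

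\begin{corollary}\label{wkb}
Let $(\mathcal E,\varphi)$ be an $\SL_r$ Higgs bundle whose spectral curve $\phi$ is simply branched and has no BPS states. Let $\rho_t$ be the monodromy of either
\begin{enumerate}
\item $\nabla_0-t\varphi$, for any holomorphic $\SL_r$ connection $\nabla_0$ on $\mathcal E$, or
\item the solution of Hitchin's equations for $(\mathcal E,-t\varphi/2)$.
\end{enumerate}
For every $\gamma$, the ordered logarithms of the moduli of the eigenvalues of $\rho_t(\gamma)$, divided by $t$, converge to $\vecl^{\,\phi}(\gamma)$ as $t\to+\infty$.
\end{corollary}

The conjecture asks for the difference in Theorem \ref{main}(3) to vanish. The second theorem shows that it need not.

\begin{theorem}\label{counter}
Let $r\geq3$.
\begin{enumerate}
\item For every $N\geq2$ there are a compact $X$, a non-empty open set $\cU$ of simply branched curves in its Hitchin base, and points $P,Q\in\widetilde X$ with the following property. Let $\phi\in\cU$, and let $h,h'$ be harmonic $\phi$-maps to $\B(K),\B(K')$. If $N$ is non-zero in the residue field of $K$ and zero in that of $K'$, then
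$$\vecd(h(P),h(Q))\neq\vecd(h'(P),h'(Q)).$$
Such maps $h,h'$ exist for every $\phi\in\cU$.
\item There is a simply branched curve $\phi$ without BPS states which has two harmonic $\phi$-maps to one building $\B(K)$, of residue characteristic zero, inducing different vector distances.
\end{enumerate}
\end{theorem}

Both theorems concern compact surfaces. They say nothing about curves over $\cc$, such as the original example of \cite{KNPS}. Theorem \ref{main} does not cover exotic buildings or buildings over skew fields. Theorem \ref{counter} does not contradict the existence of a universal building whose comparison maps are allowed to fold.

\subsection{Earlier work}

The WKB estimate along non-critical paths is proved in \cite{KNPS} for the Riemann--Hilbert problem. For the Hitchin problem it is due to Collier and Li \cite{CL} in cyclic cases and to Mochizuki \cite{Moc} for reduced spectral curves; Sagman and Smillie \cite{SS} treat arbitrary Higgs bundles. Loftin, Tamburelli and Wolf \cite{LTW} compute the exponents of all loops along rays of cubic differentials in the Hitchin component. See \cite{Ma} for quartic differentials.

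Several ideas used below come from elsewhere. The construction in \S\ref{gluing} is a form of the non-abelianization of \cite{GMN}, which Kuwagaki \cite{Kuw} carried out over Novikov fields for generic phases. The deformation in \S\ref{twisting} is Goldman's twist \cite{Gol}. The principle that analytic discs in the character variety should produce BPS states is suggested by the work of Kontsevich and Soibelman \cite{KS}. We implement it with the matroid polytopes of \cite{GGMS}.

\subsection{Organization, notation and conventions}

In \S\ref{norms} we describe harmonic $\phi$-maps locally, construct them, and connect any two by a family. In \S\ref{webs} we show that a flat subspace or lattice produces a BPS state unless it is locally standard. Theorem \ref{main} and Corollary \ref{wkb} are proved in \S\ref{translation}, and Theorem \ref{counter} in \S\ref{example}.

\begin{itemize}
\item[--] Spectral curves on $X$ are simply branched. For $U\subset X$ we put $U^*=U\cap X^*$.
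\item[--] Extension of scalars changes neither distances nor eigenvalues. So we assume that each valued field comes with a homomorphism $a\mapsto\varpi^a$ from $\rr$ to $K^*$ such that $|\varpi^a|=e^a$. The residue field is $\kk$.
\item[--] A norm is \emph{split} if it has an orthonormal basis. Split norms pass to subspaces, quotients, duals and exterior powers, and the norms on determinants are multiplicative in exact sequences.
\item[--] The \emph{residue space} $\ov V$ is the closed unit ball modulo the open one. The \emph{leading term} $[v]\in\ov V$ of $v\neq0$ is the class of $\varpi^{-\log\|v\|}v$.
\end{itemize}

\section{Norms and \texorpdfstring{$\phi$}{phi}-Maps}\label{norms}

This section does not use the absence of BPS states.

\subsection{Some properties of \texorpdfstring{$\phi$}{phi}-norms}

\begin{definition}
Let $V$ be a local system of $K$-vector spaces of rank $r$ on $X$. A \emph{$\phi$-norm} on $V$ is a family of norms $\|\cdot\|_P$, $P\in X^*$, which has a frame near each point of $X^*$. A \emph{frame} is a flat basis $e_1,\dots,e_r$, orthogonal at every point, such that $x_i=\log\|e_i\|$ satisfies $dx_i=\re\phi_i$.
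\end{definition}

A harmonic $\phi$-map is the same as a $\phi$-norm of determinant one on an $\SL_r$ local system. The extension over the branch points is provided by Proposition \ref{standard} below. If $T_{PQ}$ is parallel transport, then $d_1+\dots+d_k=\log\|\bigwedge^kT_{PQ}\|$.

We allow $\sum\phi_i\neq0$. Adding a holomorphic form $\omega$ to all sheets corresponds to tensoring with a rank one system with norm $\exp\int\re\omega$. If $\sum\phi_i=0$ and $K$ is algebraically closed, a further twist by a character of absolute value one makes the determinant trivial.

\begin{lemma}\label{frames}
Let $N$ be a flat endomorphism near $P\in X^*$.
\begin{enumerate}
\item If $\|N\|\leq1$ near $P$, then its off-diagonal part in any frame has norm $<1$ at $P$.
\item If $\|N\|_P<1$, then $1+N$ is an isometry near $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix unit $E_{ij}$ has norm $e^{x_i-x_j}$. This function is continuous, and it has no local maximum if $i\neq j$.
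\end{proof}

So the lines $L_i=\kk[e_i]$ in $\ov V_P$ do not depend on the frame, and a change of frame multiplies $[e_i]$ by a constant. They form a rank one local system $L$ on the part of $\Sigma$ over $X^*$, the \emph{residual system}. We call $v$ \emph{pure} of sheet $i$ at $P$ if $[v]_P\in L_i$. Such a vector can replace $e_i$ in a frame near $P$.

A piecewise smooth path $c$ in $X^*$, with a continuous choice of sheet $i$, is \emph{dominant} if $\re\phi_i(c')>\re\phi_j(c')$ for all $j\neq i$.

\begin{lemma}\label{dominant}
Transport along a dominant path has norm $\exp\int_c\re\phi_i$. Suppose that $[v]$ has a non-zero component in $L_i$ at the initial point. Then $d\log\|v\|=\re\phi_i$ along $c$, and at each later point $[v]$ is the parallel transport of that component in $L$.
\end{lemma}

\begin{proof}
In a frame, the $e_i$-component of $v$ is a largest one initially, and it grows strictly faster than the others. Cover $c$ by finitely many frames.
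\end{proof}

The lemma also applies to $V^*$, with sheets $-\phi_i$, and to $\bigwedge^kV$, with sheets $\sum_{i\in I}\phi_i$.

\begin{lemma}\label{splitting}
Over a simply connected domain, let the sheets be partitioned into groups $I_1,\dots,I_s$. Call a path \emph{separating} if it avoids the branch points and $\re\phi_i(c')>\re\phi_j(c')$ whenever $i$ is in an earlier group than $j$. Let $U$ be an open set such that each point of $U^*$ lies on a separating path between two fixed points $P_-$ and $P_+$. Then there is a flat decomposition $V=\bigoplus V_a$, orthogonal on $U^*$, in which $V_a$ has frames for the sheets in $I_a$.
\end{lemma}

\begin{proof}
Choose a basis $f_1,\dots,f_r$ orthogonal at $P_-$ and $P_+$, ordered by decreasing expansion. Let $I=I_1\cup\dots\cup I_a$ and $k=|I|$. Put $f=f_1\wedge\dots\wedge f_k$, and let $f^*$ be the dual element. Apply Lemma \ref{dominant} to $\bigwedge^kV$. For $R$ on a separating path we get
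\begin{align*}
1\leq\|f\|_R\|f^*\|_R&\leq\|f\|_{P_-}\,\|{\textstyle\bigwedge^k}T_{P_-R}\|\,\|{\textstyle\bigwedge^k}T_{RP_+}\|\,\|f^*\|_{P_+}\\
&=\|f\|_{P_-}\,\|{\textstyle\bigwedge^k}T_{P_-P_+}\|\,\|f^*\|_{P_+}=1.
\end{align*}
Hence $\langle f_1,\dots,f_k\rangle$ and $\langle f_{k+1},\dots,f_r\rangle$ are orthogonal at $R$, and $d\log\|f\|=\sum_I\re\phi_i$ along the path.

This gives an orthogonal decomposition into consecutive blocks $V_a$. By Lemma \ref{frames} the projectors are residually diagonal, and applying them to a frame gives frames of the $V_a$. The formula for $d\log\|f\|$ identifies the sheets.
\end{proof}

On a disc without branch points, the \emph{standard model} is $K^r$ with the norm $\max|v_i|e^{x_i}$, for fixed primitives $x_i$ of $\re\phi_i$.

At a branch point choose a coordinate in which $\re\phi_{1,2}=dm\pm d\re z^{3/2}$. The rays $\re z^{3/2}=0$ bound three closed sectors $S_j$, $j\in\zz/3$. Take a basis $s_0,s_1$ of $K^2$ and put $s_2=-s_0-s_1$. On $S_j$, declare $s_j,s_{j+1}$ orthogonal, with
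$$\log\|s_j\|=m-|\re z^{3/2}|,\qquad\log\|s_{j+1}\|=m+|\re z^{3/2}|.$$
The standard model is the orthogonal sum of this plane and lines $Ke_3,\dots,Ke_r$ as before. The basis $(s_j,s_{j+1},e_3,\dots,e_r)$ is a frame in the interior of $S_j\cup S_{j+1}$. Following $s_0$ twice around the branch point shows that $L$ has monodromy $-1$ at the ramification point.

\begin{proposition}\label{standard}
Each point of $X$ lies in a disc, depending only on $\phi$, on which every $\phi$-norm over every valued field is isomorphic to the standard model. We call such discs \emph{standard}.
\end{proposition}

\begin{proof}
Group the sheets by their values at the point, and choose a direction in which these values have distinct real parts. Nearby paths with nearly that direction are separating. So Lemma \ref{splitting} applies on a disc that depends only on $\phi$.

It remains to treat the block of rank two at a branch point. The norms $e^{-m}\|\cdot\|$ have constant determinant, and so define a map to a tree. This map is constant on the level curves of $\re z^{3/2}$. It takes transverse arcs to local geodesics, hence to geodesics. It therefore factors through an isometric embedding of the leaf space, which is a tripod.

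Choose $s_j$, of norm one at the centre, so that the $j$-th leg points towards the end $Ks_j$. The leading terms of the $s_j$ at the centre are pairwise independent. After multiplying by units, $s_0+s_1+s_2=0$.
\end{proof}

\subsection{A gluing construction}\label{gluing}

Let $A$ be a commutative ring with a multiplicative ultrametric norm and elements $\varpi^a$. The standard models make sense over $A$. A \emph{$\phi$-norm over $A$} is a normed local system of free $A$-modules which is isomorphic to a standard model near each point of $X$.

A matrix $g\in\GL_r(A)$ is an isometry between two models on an overlap if and only if it satisfies finitely many inequalities
\begin{equation}\label{ineq}
|l(g)|\leq C_l,\qquad |l'(g^{-1})|\leq C_{l'},
\end{equation}
where $l,l'$ are integral linear forms. Indeed, the overlap splits into finitely many pieces on which both models have fixed orthogonal bases. So $\phi$-norms can be specialized along homomorphisms that do not increase norms.

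Cover $X$ by finitely many standard discs $U_a$ with connected overlaps. We arrange that each branch point is in the closure of only one disc, and that both models have a frame on each overlap.

\begin{proposition}\label{correct}
Let $A$ be complete. Let $g_{ab}=g_{ba}^{-1}$ be isometries between the standard models on the overlaps, with $\|g_{ab}g_{bc}g_{ca}-1\|_P<1$ on triple overlaps. Then there is a $\phi$-norm over $A$ with the same residual system as the $g_{ab}$. At any specialization where the $g_{ab}$ form a cocycle, it is the $\phi$-norm defined by that cocycle.
\end{proposition}

\begin{proof}
Shrink the cover twice, $U''_a\Subset U'_a\Subset U_a$. On triple overlaps of the $U'_a$ the defect is at most some $\epsilon<1$. Fix $\theta>1$ with $\theta^2\epsilon<1$. Fix also $P_*\in X^*$ and a diagonal matrix unit $E_*$ of a frame at $P_*$. We will move the defects to places where they are smaller.

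\emph{Step 1.} For $P\in\ov{U''_a}$, consider the matrix units $E$ of the standard basis. In a branch disc use the basis $(s_j,s_{j+1},e_3,\dots)$, where $P$ lies in the closed sector between the bisectors of $S_j$ and $S_{j+1}$. These units are an orthogonal basis of the endomorphisms at $P$.

A \emph{route} for $(P,E)$ is a sequence of consecutive paths $c_1,\dots,c_n$ starting at $P$. Each $c_m$ lies in one of the $U'_b$ and carries a constant matrix $E_m$ in that chart, with $E_1=E$. We require:
\begin{itemize}
\item[--] $\|E_m\|<\theta\|E\|_P$ along $c_m$;
\item[--] at each junction, $\|E_{m+1}-gE_mg^{-1}\|<\kappa\|E\|_P$, where $g$ is the transition matrix;
\item[--] if $E$ is off-diagonal, then $\|E_n\|<\kappa\|E\|_P$ at the end of the route;
\item[--] if $E$ is diagonal, then the route ends at $(P_*,E_*)$.
\end{itemize}

Routes exist with $\kappa=1$. For off-diagonal $E$ one short path suffices, because $P$ is not a local minimum of $\log\|E\|$. This is clear in a frame. At a branch point, $\log\|E\|$ either has non-zero differential, or equals $-2|\re z^{3/2}|$ on one sector. A diagonal $E$ is residually the projector onto a sheet. Join that sheet to the sheet of $E_*$ by a path in the connected curve $\Sigma$, and use the corresponding diagonal unit in each frame. Lemma \ref{frames} gives the condition at the junctions.

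A route for $(P,E)$, preceded by a short segment, serves all nearby points. By compactness we can take one $\kappa<1$ for all $(P,E)$.

\emph{Step 2.} Triangulate $X$ finely, and assign to each vertex a disc $U''_a$ containing it. Each edge $e$ then has a matrix $g_e$, and each triangle $\tau$ has a holonomy $1+N_\tau$. We measure cochains in the maximum norm, and write $\lesssim$ for inequalities up to a factor that tends to $1$ with the mesh.

For a matrix-valued $1$-cochain $B$, let $N(B)$ be the defect of the matrices $(1-B_e)g_e$. Let $dB$ be the coboundary formed with the $g_e$. Multiplying out gives, for $\|B\|,\|B'\|<1$,
\begin{equation}\label{quadratic}
\|N(B+B')-N(B)+dB'\|\lesssim\max(\epsilon,\|B\|,\|B'\|)\,\|B'\|.
\end{equation}
Each edge occurs in two triangles with opposite orientations, so $\prod_\tau\det(1+N_\tau(B))=1$. Hence
\begin{equation}\label{trace}
\Big|\sum_\tau\tr N_\tau(B)\Big|\lesssim\|N(B)\|^2.
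\end{equation}

Define an $A$-linear map $S$ from $2$-cochains to $1$-cochains as follows. Expand $N_\tau$ in the matrix units at a point of $\tau$. For each unit, follow its route, taken in general position. Put the coefficient times $\pm E_m$ on every edge crossed by $c_m$. The coboundary telescopes along the route, up to the errors at the junctions and those caused by the defect. The ultrametric inequality gives
$$\|SN\|\lesssim\theta\|N\|,\qquad\Big\|N-dSN-\Big(\sum_\tau\tr N_\tau\Big)E_*\Big\|\lesssim\max(\kappa,\theta\epsilon)\|N\|,$$
where $E_*$ is placed on the triangle containing $P_*$.

Put $B_0=0$ and $B_{n+1}=B_n+SN(B_n)$. By \eqref{quadratic}, \eqref{trace} and induction,
$$\|B_n\|\lesssim\theta\epsilon,\qquad\|N(B_{n+1})\|\lesssim\max(\kappa,\theta^2\epsilon)\|N(B_n)\|.$$
For a fine mesh, $B_n$ converges to a cochain $B$ with $\|B\|<1$ and $N(B)=0$. The isometries $(1-B_e)g_e$ glue the standard models on the open stars of the vertices. At a specialization where $N(0)$ vanishes, all the $B_n$ vanish.
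\end{proof}

Let $\zz((\varpi))$ be the ring of sums $\sum n_a\varpi^a$, with $n_a\in\zz$ and finitely many non-zero terms above any bound. Its norm is $\max\{e^a:n_a\neq0\}$.

\begin{corollary}\label{exist}
Let $K$ be complete. Every rank one $\kk$-local system on $\Sigma$ minus its ramification points, with monodromy $-1$ around them, is the residual system of a $\phi$-norm over $K$. There is also a $\phi$-norm over $\zz((\varpi))$.
\end{corollary}

\begin{proof}
On each disc the given system is isomorphic to the residual system of the model. Lift the transitions to matrices that are diagonal in frames, and apply Proposition \ref{correct}. The number of ramification points is even, so there is such a system with transitions $\pm1$. This gives the last assertion.
\end{proof}

\begin{corollary}\label{connect}
Let $V^0,V^1$ carry $\phi$-norms over a complete field $K$. There is a $\phi$-norm over the Gauss completion of $K[s,1/D]$ that specializes to them at $s=0,1$. Here $D=\prod_m(1-s+sz_m)$, with $|z_m|=1$.
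\end{corollary}

\begin{proof}
Let $g^0_{ab},g^1_{ab}$ be the transition matrices. The ratio of the residual systems lies in $H^1(\Sigma,\kk^*)=H^1(\Sigma,\zz)\otimes\kk^*$. After rescaling the blocks of the trivializations of $V^1$, it is given by $\prod_m\ov z_m^{\,n_m}$. Here the $n_m$ are integral cocycles for the cover of $\Sigma$ by the components over the $U_a$.

Let $\delta_{ab}(s)$ be the matrix, diagonal in a frame, with entries $\prod_m(1-s+sz_m)^{n_m}$. Then $g^1_{ab}=g^0_{ab}\delta_{ab}(1)(1+N_{ab})$ with $\|N_{ab}\|_P<1$. Apply Proposition \ref{correct} to $g^0_{ab}\delta_{ab}(s)(1+sN_{ab})$, for $a<b$, and to the inverses of these matrices.
\end{proof}

\section{BPS States and Buildings}\label{webs}

The norm of a flat subspace is a maximum of finitely many exponentials. We show that its corner locus is a web.

\subsection{Webs from subspaces}

We use the following theorem of \cite{GGMS}. For a subspace of a direct sum $Q_1\oplus\dots\oplus Q_r$, consider the multidegrees $\nu\in\zz^r$ that occur in its Pl\"ucker vector. Every edge of their convex hull is parallel to a root $\varepsilon_i-\varepsilon_j$. (This is stated there for lines $Q_i$; the general polytope is a projection of that one.) There is only one multidegree exactly when the subspace is the sum of its intersections with the $Q_i$.

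\begin{lemma}\label{web}
Let $U$ be a standard disc and $Q$ a finite-dimensional space with a split norm. Let $Y\subset K^r\otimes Q$ be a subspace, normed by the standard model. Put $\psi(P)=\log\|y\|_P$, where $y$ generates $\det Y$. After shrinking $U$ slightly, there is a finite graph $\Gamma\subset U$ with the following properties.
\begin{enumerate}
\item Off $\Gamma$ we have $\ov Y_P=\bigoplus L_i\otimes Y_i$, with $Y_i\subset\ov Q$. The numbers $\nu_i=\dim Y_i$ are locally constant, and $d\psi=\sum\nu_i\re\phi_i$.
\item Regard $\nu$ as an integral $2$-chain on $\Sigma|_U$. Then $-\partial\nu$ is a sum of chains $c_i-c_j$ of leaf segments.
\item If $\partial\nu=0$, the decomposition in \emph{(1)} holds at every point of $U^*$. At a branch point $b$ we then have $\ov Y_b=(\kk^2\otimes Y_0)\oplus\bigoplus_{i\geq3}[e_i]\otimes Y_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a frame, decompose $y$ by multidegree. Then
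$$\psi=\max_\nu\Big(C_\nu+\sum\nu_ix_i\Big).$$
The $\nu$ that attain the maximum at $P$ are the multidegrees of $\ov Y_P$. Let $\Delta_P$ be their convex hull. If $\Delta_P$ is not a point, it has an edge, so $P$ lies on one of finitely many level sets of the functions $x_i-x_j$. These functions are non-constant and harmonic in $z$ or $\sqrt z$. So the level sets lie in a finite graph $\Gamma$ with analytic edges. We include the three rays at a branch point. This proves (1).

Take a general point $P$ on an edge of $\Gamma$, with normal vector $n$ and tangent vector $\ii n$. The polytope $\Delta_P$ is constant along the edge near $P$. So if $\varepsilon_i-\varepsilon_j$ is parallel to an edge of $\Delta_P$, then $\re(\phi_i-\phi_j)$ vanishes along the edge of $\Gamma$, and $(\phi_i-\phi_j)(n)$ is real and non-zero.

Let $\nu^\pm$ be the multidegrees on the sides $\pm n$. They maximize and minimize $\sum\nu_i\re\phi_i(n)$ on $\Delta_P$. A monotone edge path in $\Delta_P$ writes $\nu^+-\nu^-$ as a sum of roots with $(\phi_i-\phi_j)(n)>0$. For these, $(\phi_i-\phi_j)(\ii n)\in\ii\rr_{>0}$. This proves (2).

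Suppose $\partial\nu=0$. Then $\nu$ is constant on each component of $\Sigma|_U$, and $\psi$ is harmonic. At $P\in U^*$, a term that attains the maximum touches $\psi$ from below, so it equals $\psi$ near $P$. An edge of $\Delta_P$ would make some $x_i-x_j$ constant. Hence $\Delta_P$ is a point.

At $b$ we have $\nu_1=\nu_2$. Use the basis $(s_0,s_1,e_3,\dots)$, and let $\mu$ be a multidegree of $\ov Y_b$. Its term touches $\psi$ from below at $b$, on the sector $S_0\cup S_1$ of angle $4\pi/3$. So it has the same differential as $\psi$ at $b$. The only roots with zero differential at $b$ are $\pm(\varepsilon_1-\varepsilon_2)$. Therefore $\mu-\nu$ is a multiple of $\varepsilon_1-\varepsilon_2$. Since $x_1-x_2$ takes both signs on the sector, $\mu=\nu$.

Thus $\ov Y_b$ splits along this basis, and likewise along the other two bases. Put $Z_j=\{v\in\ov Q:[s_j]\otimes v\in\ov Y_b\}$. From $s_2=-s_0-s_1$ we get $Z_2\subset Z_0\cap Z_1$. By symmetry the three spaces coincide.
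\end{proof}

A $\phi$-norm \emph{with multiplicity} is one that is locally a standard model tensored with some $Q$.

\begin{proposition}\label{sub}
Suppose there are no BPS states. Let $Y$ be a sub-local system of a system carrying a $\phi$-norm with multiplicity. Then $r$ divides the rank of $Y$. If the rank is $r$, the restricted norm is a $\phi$-norm. In particular, a system carrying a $\phi$-norm is irreducible.
\end{proposition}

\begin{proof}
As in Lemma \ref{frames}, the summands $L_i\otimes\ov Q$ are intrinsic, so $\nu$ is a $2$-chain on all of $\Sigma$. If $\partial\nu$ were non-zero, Lemma \ref{web}(2) would give a BPS state. So $\nu$ is constant on the connected curve $\Sigma$. If $\nu=1$, Lemma \ref{web}(3) gives at each point of $X^*$ a pure vector of $Y$ for every sheet. These vectors form a frame near that point.
\end{proof}

\subsection{Families over a disc}\label{disc}

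Let $K$ be complete and algebraically closed. Write $F_R$ for $K(c)$ with the Gauss norm of the disc $|c|\leq R$, and $A_R\subset F_R$ for the ring of functions without poles in that disc. In this subsection we rescale $c$ so that $R=1$, and drop the subscripts. The residue field of $F$ is $\kk(c)$, and the residue ring of $A$ is $\kk[c]$.

Consider a $\phi$-norm over $F$ on a standard disc, identified with the standard model $F^r$. Let $\Lambda\subset F^r$ be a free $A$-submodule of rank $r$. Choose a monic polynomial $f$, with all its roots in the disc, such that $fA^r\subset\Lambda\subset f^{-1}A^r$.

Division with remainder by $f^2$ does not increase norms. So $Q=f^{-1}A/fA$, with the quotient norm, has the orthonormal $K$-basis $c^j/f$, $0\leq j<2\deg f$. Apply Lemma \ref{web} to
$$Y=\Lambda/fA^r\subset K^r\otimes Q,$$
and call the results $\psi_\Lambda$ and $\nu_\Lambda$. The residue space of $Y$ at $P$ is $\ov\Lambda_P/\ov f\,\kk[c]^r$, where $\ov\Lambda_P$ is the $\kk[c]$-module of leading terms of $\Lambda$.

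Off $\Gamma$, the module $\ov\Lambda_P$ is therefore a sum of rank one modules $M_i\subset L_i$, and
$$\nu_i=\dim_\kk\big(M_i/\ov f\,\kk[c]\,[e_i]\big).$$
Changing $f$ or the frame adds a constant to each $\nu_i$. Hence \emph{the chain $\partial\nu_\Lambda$ is independent of all choices.}

\begin{proposition}\label{hartogs}
Suppose there are no BPS states. Let $\Lambda$ be a local system of free $A$-modules on $X$. Then any $\phi$-norm on $\Lambda\otimes F$ restricts to a $\phi$-norm over $A$ on $\Lambda$.
\end{proposition}

\begin{proof}
The local chains $-\partial\nu_\Lambda$ glue to a cycle on $\Sigma$ made of leaf segments. So they vanish, and Lemma \ref{web}(3) applies at every $P\in X$.

The rank one modules that appear in $\ov\Lambda_P$ are fractional ideals of $\kk[c]$, so they are principal. After multiplying the blocks of the standard model by elements of norm one, we get $\ov\Lambda_P=\kk[c]^r$. Choose elements of $\Lambda$ with the same norms and leading terms at $P$ as the standard basis. They differ from that basis by $1+N$ with $\|N\|_P<1$, so they give a standard trivialization near $P$.

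In this trivialization $A^r\subset\Lambda\subset f^{-1}A^r$ for some $f$. The residue space of $\Lambda/A^r$ at $P$ is zero, so $\Lambda=A^r$.
\end{proof}

\section{Translation Vectors and Singular Perturbations}\label{translation}

Throughout this section $\phi$ has no BPS states. We first show that translation vectors take values in a countable set of periods. They are then constant in families.

\subsection{Twisting along a loop}\label{twisting}

We need two results on valued fields.
\begin{itemize}
\item[--] Robinson's theorem \cite{Rob}. Consider a finite system of polynomial equations and inequalities $|f|\leq|g|$ over an algebraically closed, non-trivially valued field. If it has a solution in a valued extension, it has one in the field itself.
\item[--] The stability theorem of Grauert and Remmert \cite[\S\S3.6.2, 5.3.2]{BGR}, \cite{Kuh}. For every finite extension of the completion $\widehat F_R$, the degree is the product of the ramification index and the residue degree.
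\end{itemize}
Our value groups are all of $\rr_{>0}$. So the second result gives every finite extension of $\widehat F_R$ an orthonormal basis.

Let $V$ carry a $\phi$-norm over a complete algebraically closed field $K$. Let $\gamma$ be a simple closed curve with monodromy $M$. Let $\Pi$ be the projector onto a generalized eigenspace of $M$; it is flat on an annulus around $\gamma$. Cut $V$ along $\gamma$ and reglue by $1+c\Pi$. This gives a local system $V_c$ over $K[c,(1+c)^{-1}]$.

\begin{proposition}\label{twist}
The system $V_c\otimes F_1$ carries a $\phi$-norm.
\end{proposition}

\begin{proof}
Let $I$ be the set of $R\in(0,1)$ such that $V_c\otimes A_R$ carries a $\phi$-norm over $A_R$. For small $R$ the matrix $1+c\Pi$ is an isometry near $\gamma$, so $I$ is not empty.

\emph{Step 1: $I$ has no largest element.} Let $R\in I$. Take a finite cover by standard trivializations over $A_R$, with no branch point in the closure of an overlap. Let $g(c)$ be a transition matrix. Then $g(0)$ is an isometry, by specialization.

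At a point $P$ of the overlap, the reduction of $g(c)$ in frames is diagonal, by Lemma \ref{frames}. Its diagonal entries are units of a polynomial ring, so they are constants. Hence
$$\|g(0)^{-1}g(c)-1\|_P<1.$$
After shrinking the cover, this holds uniformly in $P$. Only finitely many rational functions are involved. They have no poles on a slightly larger disc, and their Gauss norms are continuous in the radius. So the same trivializations define a $\phi$-norm over $A_{R'}$ for some $R'>R$.

\emph{Step 2: if $R=\sup I$, then $V_c\otimes F_R$ carries a $\phi$-norm.} Take $R_n\in I$ tending to $R$. Fix a finite cover by standard discs, and flat trivializations of $V_c$ with transitions $t_{ab}(c)$. By Proposition \ref{standard} there are matrices $B_{a,n}\in\GL_r(F_{R_n})$ such that
\begin{equation}\label{system}
B_{a,n}^{-1}\,t_{ab}\,B_{b,n}\quad\text{satisfies \eqref{ineq} for all }a,b.
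\end{equation}
In particular the monodromy of any fixed loop is bounded, independently of $n$, in the basis $B_{0,n}$.

By Proposition \ref{sub} and Burnside's theorem, the monodromies of finitely many loops span the matrix algebra at $c=0$. They therefore span it over $K(c)$. So the matrices $B_{0,n}^{-1}E_{ij}B_{0,n}$ are bounded, which says that $|B_{0,n}|\,|B_{0,n}^{-1}|$ is bounded. After multiplying by a scalar depending on $n$, all the $B_{a,n}^{\pm1}$ are bounded.

An ultralimit now solves \eqref{system} over the ultralimit of the fields $F_{R_n}$, which is a valued extension of $F_R$. By Robinson's theorem there is a solution over a finite extension $F'$ of $\widehat F_R$. Thus $V_c\otimes F'$ carries a $\phi$-norm.

By the stability theorem, this is a $\phi$-norm with multiplicity over $\widehat F_R$. Proposition \ref{sub} shows that it restricts to a $\phi$-norm on the subsystem $V_c\otimes\widehat F_R$. By density and Lemma \ref{frames}(2), the frames can be chosen over $F_R$.

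\emph{Step 3.} Suppose $R=\sup I<1$. Then $1+c$ is a unit in $A_R$, so $V_c\otimes A_R$ is defined. Step 2 and Proposition \ref{hartogs} give $R\in I$, which contradicts Step 1. Hence $\sup I=1$, and Step 2 proves the proposition.
\end{proof}

\begin{proposition}\label{period}
Let $V$ carry a $\phi$-norm over a complete algebraically closed field. Let $M$ be the monodromy of any loop, and $Y$ a generalized eigenspace of $M$. Then $\log|\det M|_Y|=\re\int_z\lambda$ for some $z\in H_1(\Sigma,\zz)$.
\end{proposition}

\begin{proof}
By Scott's theorem \cite{Sco}, the loop lifts, in some finite cover of $X$, to a loop freely homotopic to a simple one. BPS states and cycles push forward from the cover. So we may assume the loop is a simple curve $\gamma$, and take $Y=\im\Pi$.

Give $V_c\otimes F_1$ the $\phi$-norm of Proposition \ref{twist}. On $X\setminus\gamma$ it contains the system of lattices $\Lambda=V\otimes A_1$. On an annulus around $\gamma$, the continuations of $\Lambda$ from the two sides are $\Lambda^+$ and $\Lambda^-=(1+c\Pi)\Lambda^+$. The point $c=-1$ lies in the closed unit disc, so
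$$\Lambda^+/\Lambda^-\simeq Y$$
as local systems on the annulus.

Up to a local constant, $\psi_{\Lambda^+}-\psi_{\Lambda^-}$ is the logarithm of the norm of a flat generator of $\det(\Lambda^+/\Lambda^-)$, for the quotient norm. Move $\gamma$ so that it avoids the branch points and meets the graphs of $\Lambda^\pm$ in finitely many points. Lemma \ref{web}(1) gives
\begin{equation}\label{length}
\pm\log|\det M|_Y|=\int_\gamma\sum_i(\nu_{\Lambda^+,i}-\nu_{\Lambda^-,i})\re\phi_i.
\end{equation}

On each standard disc, form the $2$-chain $\nu_\Lambda$, using $\Lambda^+$ on one side of $\gamma$ and $\Lambda^-$ on the other, with the same $f$. By \S\ref{disc}, the boundaries of these chains glue to an integral cycle $z$ on $\Sigma$. Its part over $X\setminus\gamma$ consists of leaf segments, on which the integral of $\re\lambda$ vanishes. Its part over $\gamma$ contributes \eqref{length}, up to sign.
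\end{proof}

\subsection{The spectral curve determines the translation vectors}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that the fields are complete and algebraically closed. Part (2) follows from Proposition \ref{period}, by summing over eigenvalues.

For (1), fix $\gamma$. By Proposition \ref{period}, the vectors $\vecl_\rho(\gamma)$, for all $\phi$-norms over all fields, lie in one countable set. Suppose we have a $\phi$-norm over a ring $A$, and a continuous path of multiplicative seminorms on $A$ bounded by its norm. Each seminorm gives a specialization to a valued field. The translation vector is read from the Newton polygon of the characteristic polynomial, so it varies continuously along the path. It is therefore constant.

If $K=K'$, apply this to the family of Corollary \ref{connect}. The Gauss seminorms of the discs $|s|\leq R$ and $|s-1|\leq R$, for $0\leq R\leq1$, form a path from $s=0$ to $s=1$. This also settles the case where $K$ and $K'$ induce the same seminorm on $\zz$, since they then have a common valued extension.

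For the general case use the $\phi$-norm over $\zz((\varpi))$ from Corollary \ref{exist}. For a prime $p$ and $0\leq\epsilon\leq1$, consider the multiplicative seminorm
$$\Big|\sum n_a\varpi^a\Big|=\max_{n_a\neq0}\epsilon^{v_p(n_a)}e^a,$$
with $0^0=1$. These paths all meet at $\epsilon=1$, and they realize every non-archimedean multiplicative seminorm on $\zz$. This proves (1).

For (3), let $\mathrm{sp}$ denote spectral radius. We claim that there are a finite set $W\subset\pi_1(X)$ and a constant $C$ such that, for all $\gamma$ and $k$,
\begin{equation}\label{radius}
\|{\textstyle\bigwedge^k}\rho(\gamma)\|\leq C\max_{w\in W}\mathrm{sp}\big({\textstyle\bigwedge^k}\rho(\gamma w)\big).
\end{equation}
Such an estimate holds for any irreducible representation. Indeed, finitely many $w$ span its matrix algebra, the trace pairing is non-degenerate, and $|\tr|\leq\mathrm{sp}$.

The representation $\rho$ is irreducible by Proposition \ref{sub}, so its Zariski closure $H$ has reductive identity component. The Cartan decomposition \cite{BT} gives $H(K)=B\,T(K)\,B$, with $B$ bounded and $T$ a maximal torus. Hence in any algebraic representation of $H$, the norm of an element is comparable to the largest of its norms in the composition factors. This proves \eqref{radius}.

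By (1), the right side of \eqref{radius} is unchanged if $\rho$ is replaced by $\rho'$. It is then at most $C'\|\bigwedge^k\rho'(\gamma)\|$. By symmetry, the difference in (3) is bounded on pairs of points of one orbit. It is bounded everywhere because $X$ is compact and $h,h'$ are Lipschitz.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wkb}]
Take $t_n\to\infty$ and a non-principal ultrafilter $\omega$. The asymptotic cone of $\SL_r\cc/\mathrm{SU}_r$ at scale $t_n$ is the building $\B(K_\omega)$ \cite[\S3]{Par12}. Here $K_\omega$ consists of the sequences of complex numbers of at most exponential growth in $t_n$, with $|(a_n)|=\lim_\omega|a_n|^{1/t_n}$, modulo those of absolute value zero. The $\rho_{t_n}$ define a representation $\rho_\omega$ over $K_\omega$, and the hermitian metrics define an equivariant map to the cone.

In the first case this is a harmonic $\phi$-map, regular off the branch points \cite[\S4.3]{KNPS}. That proof uses only the estimate $\vecd/t\to(\int\re\phi_i)_i$ along paths on which the $\re\phi_i$ are distinct. In the second case the same estimate is Mochizuki's theorem \cite[\S2.3]{Moc}. The signs and the factor $1/2$ are chosen so that flat sections grow at exactly these rates.

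The $\omega$-limit of the vectors in the statement is $\vecl_{\rho_\omega}(\gamma)$, which equals $\vecl^{\,\phi}(\gamma)$ by Theorem \ref{main}. It does not depend on $t_n$ or $\omega$, so the limit exists.
\end{proof}

\section{The Failure of the Isometry Property}\label{example}

Fix $N\geq2$. We begin with $r=3$, on the cylinder $\cc/2\pi\zz$ with coordinate $z=x+\ii y$.

\begin{outline}
The proof of Theorem \ref{counter} has three steps.
\begin{itemize}
\item[\emph{Step 1.}] We build a spectral curve with one large sheet and two small ones. The small ones can be prescribed freely along a graph (\S\ref{curve}).
\item[\emph{Step 2.}] We show that the transport between two points has $N$ leading terms, one for each of $N$ turns around the cylinder (\S\ref{transport}).
\item[\emph{Step 3.}] We place the cylinder in a compact surface. Equivariance then makes the $N$ terms equal (\S\ref{compact}).
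\end{itemize}
\end{outline}

\subsection{The spectral curve}\label{curve}

Let $\sigma>0$ satisfy $\sigma\tanh\sigma=1$, and put
$$W=\ii z\sinh\sigma-\cos z,\qquad f=\re W=-y\sinh\sigma-\cos x\cosh y.$$
The critical points of $W$ are $n_k^-=2\pi k-\ii\sigma$ and $n_k^+=2\pi k+\pi+\ii\sigma$. At these points $f=0$ and $W''(n_k^\pm)=\mp\cosh\sigma$. Consider the rectangles
\begin{align*}
\Omega_k&=\{|x-2\pi k|<\pi,\ -\sigma<y<\sigma+1\},\\
\Omega'_k&=\{|x-2\pi k-\pi|<\pi,\ -\sigma-1<y<\sigma\}.
\end{align*}
They form a chain $\dots,\Omega_k,\Omega'_k,\Omega_{k+1},\dots$ in which only neighbours meet. Let $\Omega$ be their union.

Each point of $\Omega_k$ can be reached from the middle of its top side by a path on which $df>0$: descend almost vertically, then move horizontally away from $x=2\pi k$. Likewise each point of $\Omega'_k$ can be reached from the middle of its bottom side with $df<0$.

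We now draw a graph. Let $C$ be the real axis, bent slightly near the points of $2\pi\zz$. Attach three arcs to it, together with their translates.
\begin{itemize}
\item[--] The arc $\alpha^+$ runs horizontally to the right through $n_0^+$ and turns into the strip $0<y<\sigma$. It descends to the left along a line of small slope, and turns again to join $C$ heading right. It does so more than $N+3$ periods to the left of $0$.
\item[--] The arc $\alpha^-$ runs horizontally to the left through $n_0^-$ and turns into the strip $-\sigma<y<0$. It rises to the right, and turns to join $C$ heading left. It does so more than two periods to the right of $0$.
\item[--] The arc $\beta$ leaves $C$ at $0$ and rises to the right, parallel to the long part of $\alpha^+$. It passes through a point $P$ with $\re P=3\pi/4$, and ends at a point $Q$ with $\re Q=2\pi(N+1)+\pi/4$.
\end{itemize}
On the cylinder, $\alpha^+$ and $\beta$ are parallel spirals. So the three arcs can be taken embedded and disjoint. For small slope, $f(P)>0>f(Q)$.

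Define a quadratic differential $q$ on the union of this graph with a very small disc around $0$. On the disc let $q$ be a small multiple of $z\,dz^2$, whose three horizontal rays are the three edges at $0$. On the edges let $q=ds^2$, for a real parameter $s$ chosen so that $q$ is continuous and $|ds|=|dx|$ near $n^\pm_k$. We choose $s$ so that a period of $C$ has length $1$, the arc $\beta$ has length $(N+3)/2$ from $0$ to $P$, and the length from $P$ to $Q$ is negligible.

In the coordinate $\zeta=e^{\ii z}$, the complement of this compact set has two components, containing $0$ and $\infty$. By Mergelyan's theorem, every function that is continuous on the set and holomorphic in its interior is a uniform limit of Laurent polynomials in $\zeta$. Replace $q/dz^2$ by such an approximation.

Any two of the three edges at $0$ are joined, inside the small disc, by a short arc transverse to the foliation $\re\sqrt q=0$. Paths through $0$ are always understood to follow these short arcs. Then $\re\sqrt q$ does not vanish along any of our paths.

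Let $\Theta$ be the $s$-length of the path from $n_0^+$ to $n_0^-$ along $\alpha^+$, $C$ and $\alpha^-$. Define $b$ by
\begin{equation}\label{tuning}
\Theta-2b\sigma=-(N+1).
\end{equation}
The \emph{model curve} is
\begin{equation}\label{model}
(p-a\,dW-\ii b\,dz)(p^2-q)=\eta\,dz^3,
\end{equation}
where $a$ is large and then $\eta>0$ is small. Let $\phi$ be any spectral curve on the annulus $|y|\leq\sigma+2$ whose coefficients are close enough to those of \eqref{model}.

Away from the $n_k^\pm$, the curve has a large sheet $\phi_0$, close to $a\,dW+\ii b\,dz$, and two small sheets $\phi_\pm$, close to $\pm\sqrt q$. We let $\phi_+$ have positive real part along $C$ heading right, and continue it along $\alpha^\pm$. It is close to $dz$ near the $n_k^\pm$.

We work on a fixed compact part of $\Omega$, large enough for all the paths used below. For large $a$, the paths with $df>0$ described above are dominant for the sheet $0$. Those with $df<0$ are dominant for the dual sheet $0$. Dominance is an open condition, so all paths can be moved off the branch points.

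\begin{lemma}\label{switch}
The horizontal segment through $n_k^+$, shifted by $O(1/a)$ and run to the right, is dominant. Its sheet is $0$ at the start and $+$ at the end. The same holds for the dual sheets on the segment through $n_k^-$, run to the left.
\end{lemma}

\begin{proof}
In both cases we must show that there is a unique sheet with largest $\re\phi_j(\partial_x)$ at every point. This is an open condition, so it suffices to treat the model curve.

First let $\eta=0$. The sheets $0$ and $+$ cross at a point $n$ within $O(1/a)$ of $n_k^\pm$. Take the horizontal segment through $n$. Along it $(\phi_0-\phi_+)(\partial_x)$ has derivative $aW''+O(1)$, which is nearly real. Its real part therefore changes sign exactly at $n$, from positive to negative in the direction of travel. Also $\re\phi_+(\partial_x)>\re\phi_-(\partial_x)$ throughout.

Near $n$, let $D_\eta(z)\,dz^2$ be the squared difference of the two colliding sheets. It is holomorphic in $(z,\eta)$, and $\re D_0\geq0$ on the segment. From \eqref{model},
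$$\partial_\eta D_\eta(n)\big|_{\eta=0}=2/\phi_+(\partial_x),$$
which is close to $2$. So for small $\eta>0$ we have $\re D_\eta>0$ on the segment near $n$, and the two sheets have distinct real parts there. On the rest of the segment the strict inequalities persist.
\end{proof}

Let $\delta_k$ be the following loop on the spectral curve. It starts on the sheet $0$ over $\Omega_k\cap\Omega'_k$ and passes through $n_k^+$ onto the sheet $+$. It follows $\alpha^++2\pi k$, then $C$, then $\alpha^-+2\pi k$ backwards. Finally it passes through $n_k^-$ back onto the sheet $0$. The loops $\delta_k$ are translates of one another.

\subsection{The transport from \texorpdfstring{$P$ to $Q$}{P to Q}}\label{transport}

\begin{proposition}\label{sum}
There is a number $d_0$, depending only on $\phi$, with the following property. Let $V$ carry a $\phi$-norm on the strip $|y|<\sigma+2$, with residual system $L$. Then
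$$\log\|T_{PQ}\|=d_0\quad\text{if}\quad\sum_{k=1}^N\hol_L(\delta_k)\neq0,$$
and $\log\|T_{PQ}\|<d_0$ otherwise.
\end{proposition}

\begin{proof}
We write $\approx$ and $\lesssim$ for relations between norms that hold up to a factor as close to $1$ as we wish, by the successive choices made above.

\emph{The system of rank two.} By Lemma \ref{dominant} there is a vector $v_k$ that is pure of sheet $0$ on our compact part of $\Omega_k$. Likewise there is a covector $w_k$ that is pure of sheet $0$ on $\Omega'_k$. Normalize them by $w_k(v_k)=w_k(v_{k+1})=1$. Then $\|v_k\|$ and $\|w_k\|^{-1}$ define a single function $e^{x_0}$. We scale it so that $e^{x_0}\approx e^{af-by}$.

The spaces $V/Kv_k$ on $\Omega_k$, and $\ker w_k$ on $\Omega'_k$, have frames for the sheets $\pm$. On the overlaps, the projections from $\ker w_k$ to $V/Kv_k$ and to $V/Kv_{k+1}$ are isometries. These projections identify all the spaces with one plane $E$. It carries a norm for the sheets $\pm$, with residual system $L$.

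Over $\Omega_k\cap\Omega'_k$ we have the orthogonal decomposition $V=\ker w_k\oplus Kv_k=E\oplus K$. Put
$$u_k=v_k-v_{k+1}\in\ker w_k=E,\qquad l_k=w_k|_{\ker w_{k-1}}\in E^*.$$
The change from the $k$-th decomposition to the next one is
$$(e,t)\longmapsto\big(e+tu_k,\ t+l_{k+1}(e+tu_k)\big).$$
The transport $T_{PQ}$ is the product of these maps for $0\leq k\leq N$. Its block from $E$ to $E$ is
\begin{equation}\label{block}
B=1+\sum l_{k_m}(u_{j_{m-1}})\cdots l_{k_2}(u_{j_1})\ u_{j_m}\otimes l_{k_1},
\end{equation}
summed over $m\geq1$ and $1\leq k_1\leq j_1<k_2\leq j_2<\dots<k_m\leq j_m\leq N$.

\emph{The leading terms.} Choose a basis $e_+,e_-$ of $E$ that is a frame along a long segment of $C$. It suffices to take $e_+$ pure at the left end and $e_-$ pure at the right end. Normalize both at a point $O$ of $C$ in the small disc around $0$.

The vector $u_k$ is the class of $v_k$ modulo $v_{k+1}$. By Lemmas \ref{switch} and \ref{dominant}, it is pure of sheet $+$ just after $n_k^+$. It stays pure along $\alpha^++2\pi k$ and then along $C$ to $O$. This path runs on $C$ for at least two periods. So at $O$ the $e_-$-component of $u_k$ is $\lesssim e^{-4}\|u_k\|_O$. The same holds for $l_k$ and the dual basis, using $n_k^-$ and $\alpha^-$.

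Put $\tau_k=l_k(e_+)\,e_+^*(u_k)$. Since $w_k(v_k)=1$, Lemma \ref{dominant} gives
$$\log|\tau_k|=\re\int_{\delta_k}\lambda,\qquad[\tau_k]=\hol_L(\delta_k).$$
So all the $\tau_k$ have the same absolute value $\tau$. By \eqref{tuning},
$$\tau\approx e^{-(N+1)},\qquad\|u_j\|_O\|l_k\|_O\approx\tau e^{k-j}.$$

The scalar factors in \eqref{block} therefore have absolute value less than $1$. Every term with $j_m>k_1$ has norm $\lesssim\tau e^{-1}$ at $O$. The remaining terms are the $u_k\otimes l_k$. With $\Pi=e_+\otimes e_+^*$ we obtain
\begin{equation}\label{mainterm}
B=1+\Big(\sum_{k=1}^N\tau_k\Big)\Pi+B',\qquad\|B'\|_O\lesssim\tau e^{-1}.
\end{equation}

\emph{The norms at $P$ and $Q$.} We now measure operators from the norm at $P$ to the norm at $Q$. Transport in $E$ between $O$ and either point has norm $\lesssim e^{(N+3)/2}$. Hence $\|B'\|\lesssim e$, while $\|1\|\approx1$.

The path that enters $\beta$ from the left along $C$ is dominant for $e_+$. The path that enters from the right is dominant for $e_+^*$. So $\|\Pi\|=\|e_+\|_Q\|e_+^*\|_P$ is the exponential of an integral of $\re\lambda$, and $\|\Pi\|\approx e^{N+3}$. Define $d_0$ by
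$$e^{d_0}=\tau\|\Pi\|\approx e^2.$$
It depends only on $\phi$. By \eqref{mainterm}, $\|B\|=e^{d_0}$ if $\sum[\tau_k]\neq0$, and $\|B\|<e^{d_0}$ otherwise.

Finally, the $u_k$ and $l_k$ are bounded independently of $a$. The other three blocks of $T_{PQ}$ are thus bounded by constant multiples of $e^{-x_0(P)}$, $e^{x_0(Q)}$ and $e^{x_0(Q)-x_0(P)}$. These are less than $1$ for large $a$, because $f(P)>0>f(Q)$.
\end{proof}

For $r>3$, multiply the polynomial defining the model curve by $\prod_{j=1}^{r-3}(p-jM\,dz)$, with $M$ very large. Paths within an angle $\pi/4$ of the positive real direction separate the new sheets from each other and from the first three. Apply Lemma \ref{splitting}, with $P_\pm$ far to the left and right.

On the region used above, $V$ is then the orthogonal sum of a system of rank three and $r-3$ lines. The lines contribute entries to $\vecd$ that depend only on $\phi$. So in every rank $r\geq3$, the two cases of Proposition \ref{sum} give different vector distances.

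\subsection{Passing to a compact surface}\label{compact}

\begin{proof}[Proof of Theorem \ref{counter}]
The coefficients of the model curve are finite sums of differentials $\zeta^jdz^k$. Choose an even $m\geq4$ with $m>2|j|$ for all the $j$ that occur. Let $X$ be the compact Riemann surface of
$$w^2=1-\epsilon(\zeta^m+\zeta^{-m}),$$
with $\epsilon$ small. The differentials $\zeta^j(dz/w)^k$ are holomorphic on $X$. The branch of $w$ close to $1$ gives a copy of our annulus in $X$, on which $dz/w$ tends to $dz$ with $\epsilon$. The core of this annulus does not separate $X$.

So a non-empty open set of spectral curves on $X$ is as close to the model as we need. We may assume that they are simply branched. Subtracting the mean of the sheets maps this set onto an open set $\cU$ of the $\SL_r$ Hitchin base. This shifts $\vecd$ by an amount independent of the norm. The strip maps to $\widetilde X$, which gives the points $P$ and $Q$.

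All the $\delta_k$ project to one loop $\delta$ on $\Sigma$. For a $\phi$-norm on $X$, the sum in Proposition \ref{sum} is therefore $N\hol_L(\delta)$. It vanishes exactly when $N=0$ in the residue field. By Corollary \ref{exist}, $\phi$-norms exist in every residue characteristic. This proves (1).

For (2), take $N=2$. Choose $\phi\in\cU$ without BPS states, by rotating the phase slightly. Let $X'\to X$ be an unramified double cover to which the core of the annulus does not lift. The pull-back $\Sigma'$ of $\Sigma$ is simply branched and has no BPS states.

Consider a small circle around $n_1^+$ on the sheet $0$ of $\Sigma'$. It meets $\delta_1$ once and misses $\delta_2$. Twisting a residual system by a character dual to this circle, we can give $\hol_L(\delta_1)/\hol_L(\delta_2)$ any value. Take the values $1$ and $-1$. Corollary \ref{exist} realizes both over a complete algebraically closed field of residue characteristic zero. Proposition \ref{sum} shows that the two vector distances differ.
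\end{proof}

\section{Outlook}

The hypothesis on BPS states is used only in Propositions \ref{sub} and \ref{hartogs}. There it excludes webs that come from flat subspaces or from families over a disc. It is not clear that every BPS state arises in this way, and we do not prove a converse to Theorem \ref{main}.

\begin{question}
Which BPS states allow two harmonic $\phi$-maps to have different translation vectors?
\end{question}

The proof of Theorem \ref{main} twists by automorphisms, and so uses the field. It also uses the tripod model at the branch points.

\begin{question}
Does Theorem \ref{main} hold for all smooth spectral curves, for other semisimple groups, and for exotic buildings?
\end{question}

\end{document}
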